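\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Recovering two convex obstacles from their resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a generic pair of disjoint, strictly convex, real-analytic obstacles is determined by its Dirichlet resonances among all such pairs, in every dimension at least two. No symmetry is assumed. Zelditch had proved such a result for mirror symmetric pairs in the plane. The proof uses the higher order terms of the quantum Birkhoff normal form at the trapped ray to separate the parts of the boundary that the classical normal form mixes together.
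\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Can an obstacle be recovered from the frequencies and decay rates of the waves that it scatters? These data are recorded by its \emph{resonances}: the poles, counted with multiplicity, of the meromorphically continued resolvent of the exterior Dirichlet Laplacian. Few obstacles are known to be determined by them, the best known being the ball in $\bbR^3$ \cite{haz}.

The basic model of an obstacle that traps waves consists of two convex bodies. By a \emph{pair} we mean a union $\cO=\cO_0\cup\cO_1\subset\bbR^{n+1}$, $n\geq1$, of two disjoint compact convex bodies whose boundaries are smooth and have positive principal curvatures. A pair has exactly one periodic ray, which runs along the shortest segment between the bodies. The resonances it produces were described by Mitsuru Ikawa \cite{ik}, Christian G\'erard \cite{ge} and Alexei Iantchenko \cite{ia}. Maciej Zworski \cite{zw2} observed that wave trace methods make resonances usable for inverse problems, and this leads to the following question.

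\begin{question}\label{q:main}
Do the resonances determine a real-analytic pair up to an isometry of $\bbR^{n+1}$?
\end{question}

As far as we know, all positive answers have required symmetry. Planar pairs with two axes of symmetry are treated in \cite{isz}, and Steve Zelditch removed one of the two.

\begin{thm}\cite{z1}\label{thm:zel}
Consider the real-analytic pairs in the plane whose bodies are mirror images of each other and whose trapped ray does not end at critical points of the curvature. Within this class, the resonances determine the pair.
\end{thm}

We shall remove the remaining symmetry, in all dimensions, for generic pairs. Dilate a pair so that its bodies are at distance $1$, and choose Cartesian coordinates $(x,x_{n+1})\in\bbR^n\times\bbR$ in which the trapped ray joins $(0,0)$ to $(0,1)$. Near these points the two boundaries are the graphs
\begin{equation}\label{graphs}
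x_{n+1}=-f_0(x),\qquad x_{n+1}=1+f_1(x),\qquad f_j(x)=\tfrac12K_jx\cdot x+O(|x|^3),
\end{equation}
where $K_0$ and $K_1$ are positive definite.

\begin{defn}
A pair is \emph{generic} if, for some choice of the $x$-axes, the Taylor coefficients of $f_0$ and $f_1$ of degree at least $2$ are algebraically independent over $\bbQ$.
\end{defn}

\begin{thm}\label{main}
Let $\cO$ be a generic pair in $\bbR^{n+1}$, $n\ge1$, and let $\cO'$ be any pair with the same resonances. After an isometry, $\cO$ and $\cO'$ have the same trapped ray and their boundaries agree to infinite order at its endpoints. In particular, if both pairs are real-analytic, they are congruent.
\end{thm}

Note that $\cO'$ is not assumed to be generic or close to $\cO$. The theorem says nothing when neither pair is generic. Thus Question \ref{q:main} remains open for exceptional pairs, and Theorem \ref{thm:zel} is not a special case.

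The generic analytic pairs contain a residual set. To see this, describe pairs by their support functions, taken in the Banach space of functions on $S^n$ with a bounded holomorphic extension to a fixed complex neighbourhood. Add polynomials that vanish, together with their gradients, at the two normal directions of the trapped ray. This keeps the ray in place and moves any finite set of Taylor coefficients of $f_0,f_1$ through an open set. So, for each nonzero rational polynomial in these coefficients, the pairs on which it is nonzero for some positively oriented choice of axes form an open dense set. If a pair lies in all of these countably many sets, then almost every choice of axes makes all the polynomials nonzero, because $SO(n)$ is connected.

Symmetry plays the same role in neighbouring problems. Zelditch \cite{z2} recovers analytic plane domains with one symmetry from the wave invariants of a bouncing ball orbit, and suggests that without symmetry one may have to combine two orbits. In our problem there is no second orbit. Hamid Hezari and Zelditch \cite{hz} treat domains with the symmetries of an ellipsoid in higher dimensions, and point out the difficulty of doing with fewer. Jacopo De Simoi, Vadim Kaloshin and Martin Leguil \cite{dkl} recover analytic dispersing billiards with axial symmetries from the marked length spectrum. For Schr\"odinger operators, the normal form at a well determines potentials that are even in each variable \cite{gu}, and its quantum terms replace evenness in dimension one \cite{cg}. The recent preprints \cite{wa,we} retain a $\mathbb Z_2$ symmetry.

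Our starting point is the idea with which Emily Dryden, Diana Macedo and Rosa Sena-Dias \cite{dms}, following \cite{gw}, removed an evenness assumption for $S^1$-invariant metrics on $S^2$. Their leading semi-classical invariant is an Abel transform of the sum of two branches of the unknown function, and a higher order invariant tells the branches apart. Here there are $2^{n+1}$ branches, one for each body and each orthant of $\bbR^n$. To first order, the classical normal form sees only an Abel transform of their sum. We show that the higher order terms attach to each branch a factor $e^{h^2c}$, with a different cubic form $c$ for each branch, and we use these factors to separate them.

Unlike the invariants of \cite{dms}, ours are too complicated to invert explicitly. We use algebraic independence to reduce the problem to its linearization, a device borrowed from Robert Connelly's work \cite{c} on the global rigidity of frameworks. We then study the linearization by counting dimensions. The proof therefore gives no reconstruction procedure. It would be good to have one, and to know whether genericity is needed at all.

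In \S\ref{sec:expansion} we write down the monodromy operator of the trapped ray, show that the resonances determine its normal form, and compute the first variation of that normal form. In \S\ref{sec:inverse} we use this formula to prove Theorem \ref{main}.

\section{Asymptotic expansion of the monodromy trace}\label{sec:expansion}

Fix a pair placed as in \eqref{graphs}. Let $\mathcal H_{10}(k)$ send Dirichlet data on $\partial\cO_0$ to the restriction to $\partial\cO_1$ of the outgoing solution of $(\Delta+k^2)w=0$ outside $\cO_0$. Define $\mathcal H_{01}(k)$ symmetrically, and let $\mathcal M=\mathcal H_{01}\mathcal H_{10}$ be the \emph{monodromy operator}.

Put $h=1/k$ and $\tau(\xi)=\sqrt{1-|\xi|^2}$. Near the ray, a wave moving upwards has the form $e^{ix_{n+1}\tau(hD)/h}v$. Its restriction to a graph $x_{n+1}=f(x)$ is
\[
R_fv(x)=(2\pi h)^{-n}\iint e^{i((x-y)\cdot\xi+f(x)\tau(\xi))/h}v(y)\,dy\,d\xi .
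\]
Hence, microlocally near $(x,\xi)=(0,0)$, the operators $\mathcal H_{10},\mathcal H_{01},\mathcal M$ equal
\begin{equation}\label{H}
H_{10}=R_{f_1}e^{i\tau/h}R_{-f_0}^{-1},\qquad H_{01}=R_{f_0}e^{i\tau/h}R_{-f_1}^{-1},\qquad M=H_{01}H_{10}.
\end{equation}

Only Taylor series at the origin will matter, so we treat these operators formally. Let $\cW=\bbC[[x,\xi,h]]$, with the Weyl product
\[
F\star G=\sum_{m\ge0}\frac1{m!}\Big(\frac{ih}2\Big)^m(\partial_x\cdot\partial_{\xi'}-\partial_\xi\cdot\partial_{x'})^mF(x,\xi)G(x',\xi')\Big|_{x'=x,\ \xi'=\xi}.
\]
Give $x,\xi$ \emph{degree} $1$ and $h$ degree $2$. Let $\cW_d$ consist of the series whose terms have degree at least $d$, and let $F_{[d]}$ be the $h$-independent part of $F$ of degree $d$. For $d\geq3$ the exponentials $e^{iZ/h}$ with $Z\in\cW_d$ form a group $\cG_d$, which is normalized by $\cG_3$ and by metaplectic operators. Conjugation by $e^{iZ/h}$ is $\exp(\ad_Z)$, where $\ad_Z=\frac ih[Z,\cdot\,]$.

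For $f=O(|x|^2)$ we have $R_f\in e^{if/h}\cG_4$. Indeed, $Y_s=e^{-isf/h}R_{sf}$ satisfies
\[
Y_0=1,\qquad \partial_sY_s=\tfrac ih\,f\,\big(Y_s(\tau-1)Y_s^{-1}\big)\,Y_s,
\]
and this can be solved degree by degree inside $\cG_4$, since $f$ and $\tau-1$ lie in $\cW_2$. So, up to a factor in $\cG_4$, the kernel of $H_{10}$ is
\[
e^{i/h}(2\pi ih)^{-n/2}\exp\tfrac ih\big(f_1(y)+\tfrac12|x-y|^2+f_0(x)\big).
\]

We now normalize the quadratic part of this phase. Put $Q_j=\Id+K_j$, and let $G$ be the positive definite solution of $Q_1=GQ_0G$. Choose an orthogonal matrix $O$ that diagonalizes $G^{1/2}Q_0G^{1/2}$, and set $A_0=G^{1/2}O$ and $A_1=G^{-1/2}O$. Then
\begin{equation}\label{A}
A_0^TA_1=\Id,\qquad A_j^TQ_jA_j=\operatorname{diag}(\cosh\theta_1,\dots,\cosh\theta_n),
\end{equation}
where $0<\theta_1\le\dots\le\theta_n$ and the $\cosh^2\theta_i$ are the eigenvalues of $Q_0Q_1$. We are free to replace both $A_j$ by $A_j\sigma$, where $\sigma$ is a \emph{sign change}, that is, a diagonal matrix with entries $\pm1$.

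From now on we use the coordinate $X=A_j^{-1}x$ on $\partial\cO_j$, with dual variable $\Xi$. Let $V_j(X)$ be the part of $f_j(A_jX)$ of degree at least $3$. Then
\begin{equation}\label{Hnorm}
H_{10}\in e^{i/h}e^{iV_1/h}\,\cG_4\,\hat\rho\,e^{iV_0/h},\qquad H_{01}\in e^{i/h}e^{iV_0/h}\,\cG_4\,\hat\rho\,e^{iV_1/h},
\end{equation}
where $\hat\rho$ is the metaplectic operator with kernel
\[
(2\pi ih)^{-n/2}\exp\tfrac ih\sum_i\big(\tfrac12\cosh\theta_i\,(X_i^2+Y_i^2)-X_iY_i\big).
\]
Set
\[
\zeta_i=X_i+\Xi_i/\sinh\theta_i,\qquad \eta_i=X_i-\Xi_i/\sinh\theta_i,\qquad I_i=\zeta_i\eta_i .
\]
The automorphism $\rho F=\hat\rho F\hat\rho^{-1}$ of $\cW$ multiplies $\zeta^\alpha\eta^\beta$ by $e^{\theta\cdot(\beta-\alpha)}$. The \emph{average} $\av F\in\bbC[[I,h]]$ is obtained by keeping the monomials with $\alpha=\beta$, and $F$ is \emph{invariant} if $F=\av F$. Invariant elements commute with each other. The average is unchanged by $\rho$, by sign changes, and by conjugation by invariant elements of $\cG_3$.

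Suppose that the $\theta_i$ are linearly independent over $\bbQ$. Then $1-\rho^2$ is invertible on the kernel of the average. Working degree by degree, we find $C_0\in\cG_3$ and an invariant $B\in\cW_4$ such that
\begin{equation}\label{nf}
C_0MC_0^{-1}=e^{2i/h}\hat\rho^2e^{iB/h}.
\end{equation}
This is the quantum Birkhoff normal form \cite{g,isz}. An element of $\cG_3$ that conjugates one such form to another is invariant, as one sees from the lowest non-invariant term of its logarithm. So $B$ is unique, and $C_0$ is unique up to an invariant left factor. The element $C_1=e^{-i/h}\hat\rho^{-1}C_0H_{01}$ of $\cG_3$ conjugates $H_{10}H_{01}$ to the same form. Thus the two bodies play symmetric roles.

\begin{thm}\label{thm:invariants}
The resonances of a pair determine the distance between its bodies and the numbers $\theta_1,\dots,\theta_n$. If these are linearly independent over $\bbQ$, the resonances also determine $B$.
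\end{thm}

This is essentially contained in \cite{g,isz}; we give the argument for the operator \eqref{H}. It rests on two known formulas for the regularized wave trace
\[
u_\cO(t)=2\operatorname{tr}\big(\cos t\sqrt{-\Delta_{\bbR^{n+1}\setminus\cO}}\oplus0-\cos t\sqrt{-\Delta_{\bbR^{n+1}}}\big).
\]

\begin{lemma}[Poisson formula \cite{m,sz1,zw1}]\label{poisson}
In odd and in even dimensions, the resonances determine $u_\cO$ on $t>0$ modulo smooth functions.
\end{lemma}

\begin{lemma}[Trace formula]\label{trace}
If the bodies are at distance $1$, then $u_\cO$ is smooth for $t>0$ away from the even integers. If $r\ge1$ and $\psi\in C_0^\infty(2r-1,2r+1)$ equals $1$ near $2r$, then
\[
\int e^{ikt}\psi(t)u_\cO(t)\,dt\sim\frac1{ir}\,\partial_k\Tr M^r\qquad(k\to\infty).
\]
Here $\Tr M^r$ denotes the stationary phase expansion of the trace at the origin.
\end{lemma}

Lemma \ref{trace} is the formula of \cite{gm,bgr}, written in terms of the monodromy operator as in \cite{sz2,isz,hz}. We recall why it has this form. By the relative trace formula \cite{hsw,fs},
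\[
\int_0^\infty e^{ikt}(u_\cO-u_{\cO_0}-u_{\cO_1})(t)\,dt=i\,\partial_k\log\det(\Id-\mathcal M(k)),\qquad \operatorname{Im}k>0 .
\]
A single convex body has no periodic rays, so $u_{\cO_0}$ and $u_{\cO_1}$ are smooth for $t>0$. Expand the logarithm as $-\sum_r r^{-1}\operatorname{tr}\mathcal M^r$. In the time domain each factor $\mathcal M$ causes a delay of at least $2$, so finitely many terms contribute on any bounded interval. By propagation of singularities, the singularities of the $r$th term come from closed rays that pass $r$ times back and forth between the bodies. The only such ray is the $r$th iterate of the trapped ray, and near it $\mathcal M=M$.

\begin{proof}[Proof of Theorem \ref{thm:invariants}]
Write $M^r=e^{2ir/h}F\hat\rho^{2r}$ with $F\in\cG_3$. Stationary phase amounts to expanding $F$ and taking the trace of each term against $\hat\rho^{2r}$. A linear symplectic change of variables turns $\hat\rho$ into the dilation
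\[
w(X)\mapsto e^{-(\theta_1+\dots+\theta_n)/2}\,w(e^{-\theta_1}X_1,\dots,e^{-\theta_n}X_n),
\]
and turns $I_i$ into a nonzero multiple of $h(X_i\partial_i+\frac12)$. For a polynomial differential operator composed with a power of this dilation, the integral of the kernel over the diagonal equals the trace on $\bbC[X]$. This is checked directly for the operators $X^\alpha\partial^\beta$.

So the leading coefficient of $\Tr M^r$ is $\sum_{\alpha\in\bbN^n}e^{-2r\theta\cdot(\alpha+\frac12)}\neq0$. By Lemmas \ref{poisson} and \ref{trace}, the resonances determine the distance between the bodies, which is half the first singular time. They then determine all the series $\Tr M^r$. The leading coefficients, as $r$ varies, determine the numbers $\theta\cdot(\alpha+\frac12)$ with multiplicity, and hence $\theta$.

Now assume independence. The trace on $\bbC[X]$ is unchanged by conjugation by $C_0$, so
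\[
\Tr M^r=e^{2ir/h}\sum_{\alpha\in\bbN^n}e^{-2r\theta\cdot(\alpha+\frac12)}e^{irB_\alpha(h)/h}.
\]
Here $B_\alpha(h)=O(h^2)$ is the eigenvalue of $B$ on $X^\alpha$, a series in $h$ whose coefficients are polynomials in $\alpha$. Suppose that $B'$ gives the same traces and that $B_\alpha-B'_\alpha=h^mb(\alpha)+O(h^{m+1})$. Then $\sum_\alpha b(\alpha)e^{-2r\theta\cdot\alpha}=0$ for all $r$. The numbers $\theta\cdot\alpha$ are distinct, so letting $r\to\infty$ gives $b=0$. Hence $B_\alpha=B'_\alpha$ for all $\alpha$, and $B=B'$.
\end{proof}

Next we vary $V_0$ and $V_1$, keeping the quadratic parts fixed. The result is a formal version of Hadamard's variational formula. Put
\[
T_f=R_f\,\tau\,R_f^{-1},\qquad T_j=\tfrac12(T_{f_j}+T_{-f_j}).
\]
Since $R_f\in e^{if/h}\cG_4$, we have $T_f\equiv1-\frac12|\xi-\nabla f|^2$ modulo $\cW_3$. In the normalized coordinates this gives
\begin{equation}\label{T}
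T_j\equiv1-\tfrac12g_j(\Xi)-\tfrac12|K_jA_jX|^2\pmod{\cW_3},\qquad g_j(\Xi)=|A_j^{-T}\Xi|^2 .
\end{equation}
By \eqref{A}, the matrices of $g_0$ and $g_1$ are $A_1^TA_1$ and $A_0^TA_0$, which are inverse to each other. Write $\eps=h^2$, and let the subscript ev denote the part that is even in $h$. Define $\Lambda_j:\bbC[[X]]\to\bbC[[I,\eps]]$ by
\[
\Lambda_jW=\av{C_j(W\star T_j)C_j^{-1}}_{\rm ev}.
\]
This does not depend on the choice of $C_j$.

\begin{thm}\label{thm:variation}
If $\delta V_j=W_j$, then $\delta B_{\rm ev}=2(\Lambda_0W_0+\Lambda_1W_1)$.
\end{thm}

\begin{proof}
From the definition of $R_f$,
\begin{equation}\label{dR}
\delta R_f=\tfrac ih\,\delta f\,R_f\,\tau=\tfrac ih\,\delta f\;T_f\,R_f .
\end{equation}
Applying this to the four factors of $M$ that involve $f_0$ and $f_1$, we get
\begin{equation}\label{dM}
\tfrac hi\,\delta M\,M^{-1}=W_0T_{f_0}+H_{01}W_1(T_{f_1}+T_{-f_1})H_{01}^{-1}+MW_0T_{-f_0}M^{-1}.
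\end{equation}
Let $N$ be the right side of \eqref{nf} and put $Y=\delta C_0\,C_0^{-1}$. Differentiating \eqref{nf} gives
\[
\tfrac ih\,\delta B=C_0\,\delta M\,M^{-1}C_0^{-1}+Y-NYN^{-1}.
\]
Take averages. The last two terms cancel. Since $C_0M=NC_0$ and $C_0H_{01}=e^{i/h}\hat\rho\,C_1$, the first term gives the stated formula.
\end{proof}

We shall also need the lowest order dependence of $C_j$ on the boundary. Let $\chi^\pm$ act as $(\rho\pm1)(\rho\mp1)^{-1}$ on the kernel of the average, and as zero on invariant elements. For homogeneous polynomials $U=(U_0,U_1)$ in $X$ of the same degree, define $Z_0(U)$ and $Z_1(U)$ by
\[
Z_0(U)\pm Z_1(U)=\chi^\pm(U_0\pm U_1).
\]
These are odd in $\Xi$, because $\Xi\mapsto-\Xi$ exchanges $\rho$ and $\rho^{-1}$.

\begin{lemma}\label{cohom}
\textup{(i)} We have $C_j\in e^{iS_j/h}\cG_4$, where $S_j=Z_j(V_{0,[3]},V_{1,[3]})$.

\textup{(ii)} Suppose that a second pair has the same $K_j$ and $A_j$, and that $V_j'-V_j=U_j+O(|X|^{d+1})$ with $U_j$ homogeneous of degree $d\ge3$. Then $T_j'-T_j\in\cW_d$, and we may take $C_j'\in C_je^{iZ_j(U)/h}\cG_{d+1}$.
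\end{lemma}

\begin{proof}
For (ii), integrate \eqref{dR} and \eqref{dM} along the segment from $V$ to $V'$. This gives $T_j'-T_j\in\cW_d$ and
\[
M'\in e^{i(U_0+2\rho U_1+\rho^2U_0)/h}\,\cG_{d+1}\,M .
\]
Conjugation by $e^{iZ/h}$, with $Z$ of degree $d$, adds $(1-\rho^2)Z$ to the exponent. So the first correction $Z_0$ to $C_0$ solves
\[
(\rho^2-1)Z_0=(1+\rho^2)U_0+2\rho U_1
\]
modulo invariant elements, and we may take $\av{Z_0}=0$. The same holds with the indices exchanged. Adding and subtracting the two equations proves (ii). By \eqref{Hnorm}, the same computation with $M$ and $e^{2i/h}\hat\rho^2$ in place of $M'$ and $M$ proves (i).
\end{proof}

\section{Inverse resonance results for two convex obstacles}\label{sec:inverse}

This section contains the proof of Theorem \ref{main}. Let $\cO$ be generic and let $\cO'$ have the same resonances. Primes will refer to $\cO'$. By Theorem \ref{thm:invariants} we may assume that both distances equal $1$, and then $\theta'=\theta$.

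By \eqref{A}, the $n^2+n$ distinct entries of $K_0$ and $K_1$ are rational functions of the numbers $e^{\theta_i}$ and the entries of $A_0$. These are again $n^2+n$ numbers. They are therefore algebraically independent over $\bbQ$, and the field $\mathbb F$ that they generate is algebraic over the field generated by the entries of $K_0,K_1$. In particular, the $\theta_i$ are linearly independent over $\bbQ$. So $B'=B$.

We begin with the other consequences of genericity. Define cubic forms
\[
c_j(a)=-\tfrac14S_j(0,a),\qquad a\in\bbC^n .
\]
For $|\beta|=3$, let $c_\beta^\pm$ be the coefficient of $a^\beta$ in $c_0\pm c_1$, and let $v_\beta^\pm$ be the coefficient of $X^\beta$ in $V_0\pm V_1$.

\begin{lemma}\label{nonvanishing}
\textup{(i)} Let $U=(U_0,U_1)\neq0$ be homogeneous of degree $d\ge3$. If $d$ is odd, then $Z_j(U)(0,\Xi)\neq0$ for some $j$. If $d$ is even, then $\partial_XZ_j(U)(0,\Xi)\neq0$ for some $j$.

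\textup{(ii)} We have $c^\pm_\beta=\kappa^\pm_\beta v^\pm_\beta$, where $\kappa_\beta^+$ and $\kappa_\beta^-$ are distinct nonzero elements of $\mathbb F$ that depend only on $\theta$ and $\beta$.
\end{lemma}

\begin{proof}
Put $w_i=e^{\theta_i}$. For $m\in\mathbb Z^n\setminus\{0\}$ put $\chi^\pm(m)=(w^m\pm1)/(w^m\mp1)$, and put $\chi^\pm(0)=0$. Since $X=(\zeta+\eta)/2$,
\[
\chi^\pm X^\beta=2^{-|\beta|}\sum_{\alpha\le\beta}\binom\beta\alpha\chi^\pm(\beta-2\alpha)\,\zeta^\alpha\eta^{\beta-\alpha}.
\]
This is homogeneous of degree $\beta_i$ in $(X_i,\Xi_i)$, so different $\beta$ do not interact. Up to nonzero factors that do not depend on the sign $\pm$, the coefficients of $\Xi^\beta$ and of $X_i\Xi^{\beta-e_i}$ are
\[
\gamma^\pm_\beta=\sum_\alpha(-1)^{|\alpha|}\binom\beta\alpha\chi^\pm(\beta-2\alpha),\qquad
\gamma^\pm_{\beta,i}=\sum_\alpha(-1)^{|\alpha|}\binom\beta\alpha(\beta_i-2\alpha_i)\chi^\pm(\beta-2\alpha).
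\]
It suffices to show that $\gamma_\beta^\pm$ and $\gamma_\beta^+-\gamma_\beta^-$ are nonzero for $|\beta|$ odd, and that $\gamma^\pm_{\beta,i}\ne0$ for $|\beta|$ even and $\beta_i>0$. As the $w_i$ are algebraically independent, it is enough to show this for the corresponding rational functions of $w$.

The terms $\alpha=0$ and $\alpha=\beta$ add up to $2\chi^\pm(\beta)$ in the odd case, and to $2\beta_i\chi^\pm(\beta)$ in the even case. Substitute $w_i=s^{N_i}$, with positive integers $N_i$ chosen so that $m\cdot N\neq0$ for every nonzero $m=\beta-2\alpha$. Let $J=\beta\cdot N$. All the other terms have $|m\cdot N|<J$. So only $\chi^+(\pm\beta)$ have a pole at $s=e^{2\pi i/J}$ among the $\chi^+(m)$. Likewise, only $\chi^-(\pm\beta)$ have a pole at $s=e^{\pi i/J}$ among all the $\chi^+(m)$ and $\chi^-(m)$. Each of our rational functions therefore has a pole.
\end{proof}

By (ii), the coefficients of $c_0$ and $c_1$ are algebraically independent over $\mathbb F$. In particular,
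\begin{equation}\label{distinct}
\text{the $2^{n+1}$ cubic forms $c_j\circ\sigma$ are distinct,}
\end{equation}
where $j\in\{0,1\}$ and $\sigma$ runs over the sign changes.

To isolate the terms that separate the branches, we introduce a second grading. Give $X$ and $\Xi$ \emph{weight} $1$ and give $h$ weight $\frac32$, so that $I_i$ has weight $2$ and $\eps$ has weight $3$. Consider a monomial equal to $h^l$ times a monomial of degree $p$ in $(X,\Xi)$. In right multiplication by it, the term with $m\le p$ derivatives raises weights by $\frac32l+p-\frac m2$. In its adjoint action, the term with $m\le p$ derivatives, $m$ odd, raises weights by $\frac32l+p-\frac{m+3}2$. This gives two rules.
\begin{enumerate}
\item[(W1)] Right multiplication by $F\in\cW_{2\ell}$ raises weights by at least $\ell$. Only $F_{[2\ell]}$ can attain this bound.
\item[(W2)] For $Z\in\cW_{2\ell+2}$, the operator $\ad_Z$ raises weights by at least $\ell$. Only $Z_{[2\ell+2]}$ and $Z_{[2\ell+3]}$ can attain this bound.
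\end{enumerate}
We compute operators on $\bbC[[X]]$ by applying them to the generating function $e^{a\cdot X}$, using
\begin{equation}\label{onexp}
\begin{gathered}
e^{a\cdot X}\star F=F\big(X,\Xi+\tfrac{iha}2\big)e^{a\cdot X},\\
\ad_Ze^{a\cdot X}=\tfrac ih\Big(Z\big(X,\Xi-\tfrac{iha}2\big)-Z\big(X,\Xi+\tfrac{iha}2\big)\Big)e^{a\cdot X}.
\end{gathered}
\end{equation}

By (W2) and Lemma \ref{cohom}(i), conjugation by $C_j$ does not lower weights. Its weight preserving part is $e^{\eps D_j}$, where $\eps D_j(\partial_X,\partial_\Xi)$ is the third order term of $\ad_{S_j}$. This operator has constant coefficients, and $D_j(a,0)=c_j(a)$ by \eqref{onexp}. So $\Lambda_j$ does not lower weights, and its weight preserving part is
\[
e^{a\cdot X}\longmapsto E_j(a)=\av{e^{a\cdot X+\eps c_j(a)}}.
\]
At $\eps=0$ this is the average $W\mapsto\av W$, the Abel transform mentioned in the introduction.

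It is convenient to pass to transposes. Let $\cR=\bbC[y_1,\dots,y_n,z]$, where $y_i$ has weight $2$ and $z$ has weight $3$. Pair $\cR$ with $\bbC[[I,\eps]]$ by setting $(y^\alpha z^m,I^\alpha\eps^m)=4^{|\alpha|}(\alpha!)^2m!$, all other pairings of monomials being zero. Then multiplication by $\eps$ is transposed to $\partial_z$. Expanding in $\zeta$ and $\eta$ gives
\begin{equation}\label{pairing}
\big(F,\av{e^{a\cdot X+a'\cdot\Xi+\eps z}}\big)=F(y,z),\qquad y_i=a_i^2-(a_i')^2\sinh^2\theta_i .
\end{equation}
For a linear map $L:\bbC[[X]]\to\bbC[[I,\eps]]$ that does not lower weights, put
\[
L^*F(a)=(F,Le^{a\cdot X}).
\]
This is a polynomial in $a$ whose degree is at most the weight of $F$. By \eqref{pairing}, the weight preserving part of $\Lambda_j^*$ is the ring homomorphism
\[
\pi_jF(a)=F(a_1^2,\dots,a_n^2,c_j(a)).
\]
Its kernel contains $\Phi_j=\prod_\sigma(z-c_j(\sigma a))$, which is a polynomial in $z$ and the $y_i=a_i^2$.

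\begin{lemma}\label{support}
For every $s$ there is an $m$ such that $\Lambda_j^*$ lowers the weight of every multiple of $\Phi_j^m$ by at least $s$. The same holds for $\cO'$.
\end{lemma}

\begin{proof}
Conjugation by $C_j$ is the exponential of $\eps D_j$ plus terms that raise weights. Expand it by Duhamel's formula. By (W1) and (W2), only finitely many products contribute to a given homogeneous component of $\Lambda_j$. Their factors are differential operators with polynomial coefficients, and operators $e^{t\eps D_j}$ whose parameters $t$ add up to $1$. Now $e^{t\eps D_j}$ maps polynomial multiples of $e^{a\cdot X}$ to polynomial multiples of $e^{a\cdot X+t\eps c_j(a)}$. So each component sends $e^{a\cdot X}$ to $\av{Pe^{a\cdot X+\eps c_j(a)}}$, for some polynomial $P(a,X,\Xi,\eps)$.

By \eqref{pairing}, the transpose of this component is a finite combination, with coefficients in $\bbC[a]$, of the maps $F\mapsto\pi_j(\partial^\mu F)$. It therefore kills the multiples of a high power of $\Phi_j$. Apply this to the finitely many components that shift weights by less than $s$. Genericity was not used.
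\end{proof}

Let $\cR_D$ be the space of polynomials of weight at most $D$. Let $\nu(D)=\binom{D+n}n$ be the dimension of the space of polynomials in $a$ of degree at most $D$. By \eqref{distinct} and division with remainder in $z$, the kernel of $\pi_j$ is generated by $\Phi_j$, and the kernel of $(\pi_0,\pi_1)$ is generated by $\Phi_0\Phi_1$. These polynomials are monic in $z$, of degrees $2^n$ and $2^{n+1}$. Counting the monomials of lower degree in $z$ gives
\begin{equation}\label{ranks}
\rank\pi_j|_{\cR_D}=\nu(D)+O(D^{n-1}),\qquad\rank(\pi_0,\pi_1)|_{\cR_D}=2\nu(D)+O(D^{n-1}).
\end{equation}
We shall use the fact that, on a finite dimensional graded space, a sum of homogeneous maps has rank at least that of its top degree part. This follows by conjugating with dilations, since rank is lower semicontinuous.

The next lemma turns the equation $B=B'$ into a linear statement.

\begin{lemma}\label{linear}
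There is a constant $C$ with the following property. Let $L$ be a map that does not lower weights and whose image lies in that of $\Lambda_0'$ or $\Lambda_1'$. Then, for every finite dimensional subspace $\mathcal E\subset\cR$,
\[
\rank(\Lambda_0^*,\Lambda_1^*,L^*)|_{\mathcal E}\le\rank(\Lambda_0'^*,\Lambda_1'^*)|_{\mathcal E}+C .
\]
\end{lemma}

\begin{proof}
Let $\mathbb K\subset\bbC$ be the field generated by $\mathbb F$, $i$ and the entries of $A_0'$. By construction, each coefficient of $B$ is a polynomial over $\mathbb K$ in the coefficients of $V_0$ and $V_1$. The same holds for $B'$, $V_0'$ and $V_1'$.

Let $\mathbb F_d$ be the field generated by the Taylor coefficients of $f_0,f_1$ of degree less than $d$. The transcendence degree of $\mathbb K\mathbb F_d$ over $\mathbb F_d$ is finite and nonincreasing in $d$, so it is constant for $d\geq d_0$, say, with $d_0\ge3$. It follows that the Taylor coefficients of degree at least $d_0$ are algebraically independent over $\mathbb K\mathbb F_{d_0}$.

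Let $W_0,W_1\in\bbC[[X]]$ vanish to order $d_0$. In characteristic zero, a derivation may be prescribed freely on algebraically independent elements and extended to any larger field. So there is a derivation $\delta$ of $\bbC$ that vanishes on $\mathbb K\mathbb F_{d_0}$ and, acting on coefficients, satisfies $\delta V_j=W_j$. Apply $\delta$ to the coefficients of $B=B'$. The chain rule and Theorem \ref{thm:variation} give
\[
\Lambda_0W_0+\Lambda_1W_1=\Lambda_0'(\delta V_0')+\Lambda_1'(\delta V_1').
\]
Hence, if $\Lambda_0'^*F=\Lambda_1'^*F=0$, then $\Lambda_0^*F$ and $\Lambda_1^*F$ have degree less than $d_0$. Also $L^*F=0$. So we may take $C=2\nu(d_0)$.
\end{proof}

We draw two conclusions from this bound. The first says that $\cO'$ has the same branches as $\cO$.

\begin{lemma}\label{cubics}
Each of $c_0,c_1$ is of the form $c_0'\circ\sigma$ or $c_1'\circ\sigma$ for some sign change $\sigma$.
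\end{lemma}

\begin{proof}
Suppose that $c_j$ is not of this form. Then $\pi_j(\Phi_0'\Phi_1')\neq0$. Fix a positive integer $s$, take $m$ as in Lemma \ref{support} for both $\Lambda_0'$ and $\Lambda_1'$, and let $\Psi=(\Phi_0'\Phi_1')^m$, of weight $e$. Consider the graded space
\[
\mathcal E=\cR_{D-s}+\Psi\,\cR_{D-e}.
\]
By the choice of $m$, the rank of $(\Lambda_0'^*,\Lambda_1'^*)$ on $\mathcal E$ is at most $2\nu(D-s)$.

On the other hand, the rank of $(\Lambda_0^*,\Lambda_1^*)$ on $\mathcal E$ is at least that of $(\pi_0,\pi_1)$. By \eqref{ranks}, the weights up to $D-s$ contribute $2\nu(D-s)+O(D^{n-1})$ to the latter. Since $\pi_j\Psi\ne0$, the remaining weights contribute at least
\[
\nu(D-e)-\nu(D-s-e)+O(D^{n-1}).
\]
The constants in these error terms come from \eqref{ranks} and do not depend on $s$. Apply Lemma \ref{linear} with $L=0$, divide by $D^{n-1}$ and let $D\to\infty$. We find that $s/(n-1)!$ is bounded independently of $s$, which is absurd.
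\end{proof}

The second conclusion says that most perturbations of $\Lambda_j$ cannot be produced by $\cO'$.

\begin{lemma}\label{compare}
Let $\ell\geq1$, $Z\in\cW_{2\ell+2}$ and $T\in T_j+\cW_{2\ell}$. Suppose that the image of
\[
LW=\av{C_je^{iZ/h}(W\star T)e^{-iZ/h}C_j^{-1}}_{\rm ev}
\]
lies in that of $\Lambda_j'$. Then
\[
(T-T_j)_{[2\ell]}(0,\Xi)=0\qquad\text{and}\qquad\partial_XZ_{[2\ell+2]}(0,\Xi)=0 .
\]
If moreover $Z_{[2\ell+2]}=0$, then $Z_{[2\ell+3]}(0,\Xi)=0$.
\end{lemma}

\begin{proof}
By (W1) and (W2), $L-\Lambda_j$ raises weights by at least $\ell$. By \eqref{onexp}, the part that raises them by exactly $\ell$ sends $e^{a\cdot X}$ to
\[
\eps^\ell\av{e^{\eps D_j}\big(p(a)+b(a)\cdot X+\tilde b(a)\cdot\Xi+\eps q_0(a)\big)e^{a\cdot X}}.
\]
Here $p$, $b$, $\tilde b$ and $q_0$ are nonzero constant multiples of
\[
(T-T_j)_{[2\ell]}(0,a),\quad\partial_XZ_{[2\ell+2]}(0,a),\quad\partial_\Xi Z_{[2\ell+2]}(0,a),\quad Z_{[2\ell+3]}(0,a),
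\]
respectively. We have $X_ie^{a\cdot X}=\partial_{a_i}e^{a\cdot X}$. Also $e^{\eps D_j}(\Xi_ie^{a\cdot X})$ is $e^{a\cdot X+\eps c_j(a)}$ times the sum of $\Xi_i$ and $\eps$ times a polynomial in $a$. Finally, $\av{\Xi_ie^{a\cdot X}}=0$ by \eqref{pairing}. So the expression above equals
\[
\eps^\ell\,(b\cdot\partial_a+p+\eps q)\,E_j(a)
\]
for a polynomial $q(a)$, and $q=q_0$ when $\tilde b=0$. Its transpose is
\[
\mathcal LF=(b\cdot\partial_a+p)\,\pi_j(\partial_z^\ell F)+q\,\pi_j(\partial_z^{\ell+1}F).
\]
It remains to show that $b$, $p$ and $q$ vanish.

Let $\Phi=\Phi_0\Phi_1$ and $\omega=\pi_j(\partial_z\Phi)$. By \eqref{distinct}, $\omega\neq0$. If $q\ne0$, we use the identity
\[
\mathcal L(\Phi^{\ell+1}G)=(\ell+1)!\,q\,\omega^{\ell+1}\pi_jG .
\]
If $q=0$ but $(b,p)\neq0$, we use
\[
\mathcal L(\Phi^\ell G)=\ell!\,(b\cdot\partial_a+p)(\omega^\ell\pi_jG).
\]
In the second case, the kernel of $b\cdot\partial_a+p$ on polynomials of degree at most $D$ has dimension $O(D^{n-1})$. This is clear if $b=0$. Otherwise, a solution is determined by its restriction to a hyperplane that is transverse to $b$ at some point.

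In both cases, \eqref{ranks} shows that $\mathcal L$ has rank at least $\nu(D)-O(D^{n-1})$ on the multiples of $\Phi$ in $\cR_D$. These multiples are killed by $\pi_0$ and $\pi_1$. Therefore
\[
\rank(\Lambda_0^*,\Lambda_1^*,L^*-\Lambda_j^*)|_{\cR_D}\ge\rank(\pi_0,\pi_1,\mathcal L)|_{\cR_D}\ge3\nu(D)-O(D^{n-1}).
\]
By Lemma \ref{linear}, the left side is at most $2\nu(D)+C$. This is a contradiction for large $D$.
\end{proof}

We can now recover the Taylor series of $f_0$ and $f_1$. We treat the quadratic terms, the cubic terms and the higher terms in turn.

\medskip
\noindent\emph{The quadratic terms.} By \eqref{distinct} and Lemma \ref{cubics}, after exchanging the bodies of $\cO'$ if necessary, we have $c_j'\circ\sigma_j=c_j$ for some sign changes $\sigma_0,\sigma_1$. Replacing both $A_j'$ by $A_j'\sigma_0$, we may assume that $\sigma_0=\Id$.

Fix $j$, and let $\sigma_j$ act on both $X$ and $\Xi$. Since the average is unchanged by sign changes, $W\mapsto\Lambda_j'(W\circ\sigma_j)$ is given by the formula for $\Lambda_j'$ with $C_j'\circ\sigma_j$ and $T_j'\circ\sigma_j$ in place of $C_j'$ and $T_j'$. The cubics $S_j'\circ\sigma_j$ and $S_j$ are odd in $\Xi$ and agree at $X=0$. So their difference is $v(X)\cdot\Xi$ for a quadratic vector field $v$, and
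\[
C_j'\circ\sigma_j=C_j\,e^{iZ/h}\,e^{iv\cdot\Xi/h}\qquad\text{with }Z\in\cW_4 .
\]
Conjugation by $e^{iv\cdot\Xi/h}$ acts on $\bbC[[X]]$ as the invertible substitution $\varphi=\exp(v\cdot\partial_X)$. It changes $T_j'\circ\sigma_j$ only by an element of $\cW_3$. Hence
\[
LW=\Lambda_j'\big((\varphi^{-1}W)\circ\sigma_j\big)
\]
has the form required in Lemma \ref{compare}, with $\ell=1$ and $T\equiv T_j'\circ\sigma_j$ modulo $\cW_3$. That lemma and \eqref{T} give
\[
g_j'\circ\sigma_j=g_j\qquad(j=0,1).
\]

In particular $g_0'=g_0$. Taking inverse matrices, we get $g_1'=g_1$. Thus $A_0'^TA_0'=A_0^TA_0$, so $A_0'A_0^{-1}$ is orthogonal. After applying to $\cO'$ an isometry that fixes the trapped ray, we have $A_j'=A_j$, and then $K_j'=K_j$ by \eqref{A}.

We have also shown that $g_1\circ\sigma_1=g_1$. The entries of $A_0$ are algebraically independent, so $A_0^TA_0$ has no zero entry. Hence $\sigma_1=\pm\Id$.

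\medskip
\noindent\emph{The cubic terms.} To exclude $\sigma_1=-\Id$, we look at the coefficient $b_0$ of the monomial $\eps$ in $B$. This monomial has weight $3$. By Theorem \ref{thm:variation}, $b_0$ does not depend on the terms of $V_j$ of degree at least $4$, and its derivative in a cubic direction $(W_0,W_1)$ is $2\sum_jc_j(\partial_X)W_j$. The forms $c_j$ depend linearly on the cubic terms of $V_0$ and $V_1$. Integrating from $V=0$ and using Lemma \ref{nonvanishing}(ii), we obtain
\[
b_0=b_{00}+\sum_jc_j(\partial_X)V_{j,[3]}=b_{00}+\frac12\sum_{|\beta|=3}\beta!\left(\frac{(c_\beta^+)^2}{\kappa_\beta^+}+\frac{(c_\beta^-)^2}{\kappa_\beta^-}\right),
\]
where $b_{00}$ depends only on $K_0$ and $K_1$. The same formula holds for $\cO'$, with the same $b_{00}$.

If $\sigma_1=-\Id$, then $c_0'=c_0$ and $c_1'=-c_1$, so that $c_\beta'^\pm=c_\beta^\mp$. The equation $b_0'=b_0$ then reads
\[
\sum_{|\beta|=3}\beta!\left(\frac1{\kappa_\beta^+}-\frac1{\kappa_\beta^-}\right)\big((c_\beta^+)^2-(c_\beta^-)^2\big)=0 .
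\]
This is impossible, because $\kappa_\beta^+\neq\kappa_\beta^-$ and the $c_\beta^\pm$ are algebraically independent over $\mathbb F$. Hence $\sigma_1=\Id$ and $c_j'=c_j$. By Lemma \ref{nonvanishing}(ii), $V_j'$ and $V_j$ have the same cubic terms.

\medskip
\noindent\emph{The higher terms.} Suppose that the Taylor series of $(V_0',V_1')$ and $(V_0,V_1)$ differ. Let $U\neq0$ be the lowest homogeneous part of the difference. It has degree $d\geq4$. Put $\ell=\lfloor d/2\rfloor-1\geq1$, so that $d$ is $2\ell+2$ or $2\ell+3$.

By Lemma \ref{cohom}(ii), $L=\Lambda_j'$ has the form required in Lemma \ref{compare}, with $T=T_j'$, $Z\in\cW_d$ and $Z_{[d]}=Z_j(U)$. If $d$ is even, that lemma gives $\partial_XZ_j(U)(0,\Xi)=0$ for both $j$. If $d$ is odd, then $Z_{[2\ell+2]}=0$, and it gives $Z_j(U)(0,\Xi)=0$ for both $j$. Either conclusion contradicts Lemma \ref{nonvanishing}(i).

\medskip
Thus $f_j'$ and $f_j$ have the same Taylor series for $j=0,1$. If both pairs are real-analytic, then $\partial\cO_j$ and $\partial\cO_j'$ are compact connected analytic hypersurfaces with an open piece in common, so they coincide. This completes the proof of Theorem \ref{main}. \qed

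\begin{thebibliography}{HSW}

\bibitem[BGR]{bgr} C. Bardos, J.-C. Guillot and J. Ralston, {\em La relation de Poisson pour l'\'equation des ondes dans un ouvert non born\'e}, Comm. Partial Differential Equations {\bf 7} (1982), 905--958.

\bibitem[CG]{cg} Y. Colin de Verdi\`ere and V. Guillemin, {\em A semi-classical inverse problem I: Taylor expansions}, Progr. Math. {\bf 292} (2011), 81--95.

\bibitem[C]{c} R. Connelly, {\em Generic global rigidity}, Discrete Comput. Geom. {\bf 33} (2005), 549--563.

\bibitem[DKL]{dkl} J. De Simoi, V. Kaloshin and M. Leguil, {\em Marked length spectral determination of analytic chaotic billiards with axial symmetries}, Invent. Math. {\bf 233} (2023), 829--901.

\bibitem[DMS]{dms} E. Dryden, D. Macedo and R. Sena-Dias, {\em Recovering $S^1$-invariant metrics on $S^2$ from the equivariant spectrum}, arXiv preprint (2015).

\bibitem[FS]{fs} Y.-L. Fang and A. Strohmaier, {\em Trace singularities in obstacle scattering and the Poisson relation for the relative trace}, Ann. Math. Qu\'e. {\bf 46} (2022), 55--75.

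\bibitem[Ge]{ge} C. G\'erard, {\em Asymptotique des p\^oles de la matrice de scattering pour deux obstacles strictement convexes}, M\'em. Soc. Math. France {\bf 31} (1988).

\bibitem[G]{g} V. Guillemin, {\em Wave-trace invariants}, Duke Math. J. {\bf 83} (1996), 287--352.

\bibitem[GM]{gm} V. Guillemin and R. Melrose, {\em The Poisson summation formula for manifolds with boundary}, Adv. Math. {\bf 32} (1979), 204--232.

\bibitem[GU]{gu} V. Guillemin and A. Uribe, {\em Some inverse spectral results for semi-classical Schr\"odinger operators}, Math. Res. Lett. {\bf 14} (2007), 623--632.

\bibitem[GW]{gw} V. Guillemin and Z. Wang, {\em Semiclassical spectral invariants for Schr\"odinger operators}, J. Differential Geom. {\bf 91} (2012), 103--128.

\bibitem[HSW]{hsw} F. Hanisch, A. Strohmaier and A. Waters, {\em A relative trace formula for obstacle scattering}, Duke Math. J. {\bf 171} (2022), 2233--2274.

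\bibitem[HaZ]{haz} A. Hassell and M. Zworski, {\em Resonant rigidity of $S^2$}, J. Funct. Anal. {\bf 169} (1999), 604--609.

\bibitem[HZ]{hz} H. Hezari and S. Zelditch, {\em Inverse spectral problem for analytic $(\mathbb Z/2\mathbb Z)^n$-symmetric domains in $\bbR^n$}, Geom. Funct. Anal. {\bf 20} (2010), 160--191.

\bibitem[Ia]{ia} A. Iantchenko, {\em Scattering poles near the real axis for two strictly convex obstacles}, Ann. Henri Poincar\'e {\bf 8} (2007), 513--568.

\bibitem[ISZ]{isz} A. Iantchenko, J. Sj\"ostrand and M. Zworski, {\em Birkhoff normal forms in semi-classical inverse problems}, Math. Res. Lett. {\bf 9} (2002), 337--362.

\bibitem[Ik]{ik} M. Ikawa, {\em On the poles of the scattering matrix for two strictly convex obstacles}, J. Math. Kyoto Univ. {\bf 23} (1983), 127--194.

\bibitem[M]{m} R. Melrose, {\em Scattering theory and the trace of the wave group}, J. Funct. Anal. {\bf 45} (1982), 29--40.

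\bibitem[SZ1]{sz1} J. Sj\"ostrand and M. Zworski, {\em Lower bounds on the number of scattering poles II}, J. Funct. Anal. {\bf 123} (1994), 336--367.

\bibitem[SZ2]{sz2} J. Sj\"ostrand and M. Zworski, {\em Quantum monodromy and semi-classical trace formulae}, J. Math. Pures Appl. {\bf 81} (2002), 1--33.

\bibitem[Wa]{wa} K. Wang, {\em An inverse theorem for partially symmetric two-dimensional semiclassical Schr\"odinger operators}, arXiv:2608.04796.

\bibitem[We]{we} Q. Wei, {\em Generic spectral determination of semiclassical Schr\"odinger operators with $\mathbb Z_2$-symmetry}, arXiv:2608.11111.

\bibitem[Z1]{z1} S. Zelditch, {\em The inverse resonance problem for $\mathbb Z_2$-symmetric analytic obstacles in the plane}, IMA Vol. Math. Appl. {\bf 137} (2004), 289--321.

\bibitem[Z2]{z2} S. Zelditch, {\em Inverse spectral problem for analytic domains II: $\mathbb Z_2$-symmetric domains}, Ann. of Math. {\bf 170} (2009), 205--269.

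\bibitem[Zw1]{zw1} M. Zworski, {\em Poisson formula for resonances in even dimensions}, Asian J. Math. {\bf 2} (1998), 609--617.

\bibitem[Zw2]{zw2} M. Zworski, {\em A remark on inverse problems for resonances}, Inverse Probl. Imaging {\bf 1} (2007), 225--227.

\end{thebibliography}
\end{document}
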